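\documentclass[11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Tr}{\operatorname{trace}}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Ex}{\mathbb E}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\rl}{\varrho_{\rm long}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\summary}[1]{\hrule\smallskip\noindent\textbf{Summary}\\\textit{#1}\smallskip\hrule\bigskip}

\title{Macroscopic Cycles in the Bose--Hubbard Model\\ with Hopping of Finite Range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Feynman cycles of the Bose--Hubbard model
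\[
H^{\rm BH}=\frac1{2D}\sum_{0<|x-y|\le L}(a_x^*-a_y^*)(a_x-a_y)+\lambda\sum_x n_x(n_x-1),
\qquad D=(2L+1)^d-1,
\]
in dimension $d\ge3$, for finite $\lambda$ and for hard cores. When the hopping has infinite range, the density of long cycles was found by Boland and Pul\'e for hard cores and conjectured by Boland for finite $\lambda$.

We show that their formulae also govern hopping of finite range. At every point of the mean-field condensed phase, and for every sufficiently large fixed $L$, macroscopic cycles occur in the thermodynamic limit. As $L\to\infty$, uniformly in the volume, the density on cycles of each finite length tends to Boland's expression. All remaining particles lie on macroscopic cycles, whose lengths follow the Poisson--Dirichlet law. No symmetry-breaking term is used. It follows that the long cycle density can strictly exceed the condensate density when the range is finite.
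\end{abstract}

\section{Introduction}
\summary{We recall what is known about infinite cycles of interacting bosons, explain why the passage from the complete graph to a lattice is difficult, and credit the methods that we borrow.}

\subsection{Bose--Einstein Condensation and Cycle Lengths}

In 1953 Feynman \cite{Fey} suggested that condensation should be visible in the permutation which closes the particle trajectories, some of whose cycles should become infinite. S\"ut\H{o} \cite{Suto} proved this for the ideal and mean-field gases, and Dorlas, Martin and Pul\'e \cite{DMP} for a perturbed mean-field gas. In these models the density on long cycles equals that of the condensate. Ueltschi \cite{Uel} argued that strong interactions can destroy the equality.

Boland and Pul\'e \cite{BP} confirmed this for hard-core bosons with infinite-range hopping, a model solved by T\'oth \cite{Toth} and Penrose \cite{Pen}. For finite repulsion Boland \cite{Bol} proposed a formula for the cycle densities. He proved it in the absence of condensation and in the presence of a symmetry-breaking source, and left the condensed phase as a conjecture. These are the main results of the thesis \cite{Thesis}.

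They concern the complete graph, where a particle that has moved has little chance of coming back. On a lattice it may come back after any number of periods. A mean-field limit controls cycles of bounded length, but it cannot show that any cycle is infinite while the range stays fixed.

Macroscopic cycles are well understood when the cycles do not interact, see \cite{BU,Sun}. Quitmann and Taggi \cite{QT} obtained them for reflection positive loop models, which include a Bose gas in discrete time. For continuum gases see the arguments of S\"ut\H{o} \cite{Suto2} and the variational formula of K\"onig \cite{Kon}. The closest progress concerns the random interchange process. After Schramm \cite{Sch} on the complete graph and Elboim and Sly \cite{ES} for $d\ge5$, Klippel \cite{Kli} has just proved that for $d\ge3$ and large times it has macroscopic cycles with the Poisson--Dirichlet law. He builds on the proof of order in the Heisenberg ferromagnet in \cite{OAI}. In the interchange process the jumps are independent, whereas the jumps of interacting bosons are not. We know of no earlier proof of infinite cycles for the Bose--Hubbard model with hopping of finite range.

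We give such a proof throughout the mean-field condensed phase. Our starting point is that jumps which are close in space and time can be reconnected without any change of weight. Conditionally, the cycles are then the circuits of a uniformly routed directed graph.

From \cite{OAI,Kli} we take the negative correlation of returns, the comparison with a Markov walk, and the induction over sets of marked points. The Poisson--Dirichlet law comes, as in \cite{Kli}, from a uniform permutation of short arcs. Our graph has defects of all sizes, and we need to reach one given vertex of it. For this we use a cascade of cubes, of a kind familiar in percolation \cite{Sap}, together with additional marked points chosen at random.

\subsection*{Outline}
Section \ref{s:model} states the results and Section \ref{s:rep} sets up the cycle representation. Section \ref{s:short} treats the short cycles. Section \ref{s:route} is a self-contained study of random routing, which Section \ref{s:free} connects with the bosons. The proof is completed in Section \ref{s:long}.

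\section{The Model and Previously Derived Results}\label{s:model}
\summary{We define the model and the single-site quantities of Bru, Dorlas and Boland. We check that the order parameter is unique and state the main theorem.}

Let $\Lambda=(\mathbb Z/\ell\mathbb Z)^d$ with $\ell\ge2L+1$ and $V=\ell^d$. Put $t_{xy}=1/D$ if $0<|x-y|\le L$ in the maximum norm, and $t_{xy}=0$ otherwise. Fix $\beta>0$, $\mu\in\mathbb R$ and $0<\lambda\le\infty$, and write
\[
H=H^{\rm BH}-\mu N=\sum_xE(n_x)-\sum_{x,y}t_{xy}a_x^*a_y,\qquad E(n)=(1-\mu)n+\lambda n(n-1).
\]
For $\lambda=\infty$ all operators are restricted to the states of finite energy. The case $\ell=2L+1$ is the infinite-range model, with $1/(V-1)$ in place of $1/V$.

As in \cite{DMP,Thesis}, the particle number $N$ and the permutation $\pi\in S_N$ have a joint law $\Prob$ proportional to $\Tr[U_\pi e^{-\beta H}]/N!$, the trace being over $N$ distinguishable particles. Let $c_{L,\ell}(q)$ be the mean number of particles on cycles of length $q$, divided by $V$.

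On a single site define
\[
h_q(r)=E(n+q)-r(a+a^*),\qquad z(r)=\Tr e^{-\beta h_0(r)} .
\]
Bru and Dorlas \cite{BD} showed that the infinite-range pressure is $\max_{r\ge0}[\beta^{-1}\ln z(r)-r^2]$, and that the condensate density is the square of the maximiser.

\begin{lemma}\label{l:unique}
The maximiser $r_\mu$ is unique.
\end{lemma}
\begin{proof}
The function $z$ is even and entire. Since $r(a+a^*)\le r^{2/3}n+r^{4/3}$, we have $|z(r)|\le z(|r|)\le\exp(C+C|r|^{4/3})$. If its zeros are imaginary, Hadamard's theorem gives $z(r)=z(0)\prod_i(1+r^2/s_i)$ with $s_i>0$. Then $\ln z$ is strictly concave in $r^2$, and the lemma follows.

For $\lambda=\infty$, $z$ is a multiple of $\cosh\bigl(\beta\sqrt{r^2+(1-\mu)^2/4}\bigr)$, whose zeros are imaginary. For $\lambda<\infty$ take $p$ spins $\frac12$, let $n$ count the up spins, and consider
\[
E(n)-rp^{-1/2}\sum_i\sigma^x_i+g\sum_{i<j}(1-\sigma_i\cdot\sigma_j).
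\]
By the theorem of Suzuki and Fisher \cite{SF}, pair couplings $J^x\ge|J^y|,|J^z|$ and a real field in the $z$ direction allow zeros only at imaginary fields in the $x$ direction. Here $J^x=J^y=g$ and $J^z=g-\lambda/2$. As $g\to\infty$ only symmetric vectors remain, and on them $\sum_i\sigma_i^x$ has matrix elements $\sqrt{k(p-k+1)}$. As $p\to\infty$ the Taylor coefficients in $r$ increase to those of $z$. Hurwitz's theorem finishes the proof.
\end{proof}

The expressions proposed in \cite{Bol,Thesis} are
\begin{equation}\label{e:formula}
\rho=\la n\ra_{h_0(r_\mu)},\qquad c(q)=\frac{\Tr e^{-\beta h_q(r_\mu)}}{z(r_\mu)},\qquad \rl=\rho-\sum_{q\ge1}c(q).
\end{equation}
Recall that the Poisson--Dirichlet law PD(1) is the limiting law of the decreasing cycle lengths, divided by $g$, of a uniform permutation of $g\to\infty$ objects \cite{King}.

\begin{theorem}\label{t:main}
Let $d\ge3$. The following hold along every sequence with $L\to\infty$ and $\ell\ge2L+1$.
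\begin{enumerate}
\item[(a)] $\la N\ra/V\to\rho$, and $c_{L,\ell}(q)\to c(q)$ for every $q$.
\item[(b)] The decreasing sequence of cycle lengths, divided by $V$, converges in law to $\rl$ times a PD(1) sequence, in the space of square-summable sequences. For $\alpha>0$,
\begin{equation}\label{e:macro}
\sum_{q\ge\alpha V}c_{L,\ell}(q)\to(\rl-\alpha)_+ .
\end{equation}
\item[(c)] $\rl>0$ if and only if $r_\mu>0$. The condensate density satisfies
\[
\limsup V^{-2}\sum_{x,y}\la a_x^*a_y\ra\le r_\mu^2 .
\]
\end{enumerate}
\end{theorem}

Since $\ell$ is arbitrary, the thermodynamic limit may be taken first. Put
\[
\rl^-(L)=\lim_{Q\to\infty}\liminf_{\ell\to\infty}\sum_{q>Q}c_{L,\ell}(q),
\]
and define $\rl^+(L)$ with $\limsup$.

\begin{corollary}\label{c:main}
Let $d\ge3$. Then $\rl^\pm(L)\to\rl$ as $L\to\infty$. If $r_\mu>0$, there is an $L_0$ such that for all $L\ge L_0$ and all $\ell\ge 2L+1$, a mean density of at least $\rl/4$ lies on cycles of length at least $\rl V/2$.
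\end{corollary}

\section{Cycle Representation of the Partition Function}\label{s:rep}
\summary{We describe the cycles through world lines and interpret $c(q)$. We then bound occupation numbers and numbers of jumps, uniformly in $L$ and $\ell$.}

\subsection{World Lines}
Expand $e^{-\beta H}$ in the hopping term. A \emph{configuration} consists of occupation numbers at time $0$ and finitely many jumps $x\to y$ at times in $[0,\beta)$, after which the occupation numbers are restored. A jump consists of two \emph{events}, a departure at $x$ and an arrival at $y$. An event has \emph{level} $k$ if it changes the occupation of its site between $k-1$ and $k$. The \emph{history} of $x$ is the function $\sigma_x(\tau)=n_x(\tau)$. A configuration has weight
\begin{equation}\label{e:weight}
\prod_{\rm jumps}t_{xy}\,d\tau\,\prod_xW(\sigma_x),\qquad
W(\sigma)=e^{-\int_0^\beta E(\sigma(\tau))d\tau}\prod_{\rm events}\sqrt k .
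\end{equation}

In a periodic history the square roots combine to the product of the levels of the departures. This counts the ways of deciding which particle leaves. The Feynman--Kac formula for labelled particles therefore describes the cycles as follows. Keep the particles of each site in a list, and append arrivals to it. At a departure remove a uniformly chosen entry. At time $\beta$ identify the list with that of time $0$ by a uniform permutation. These choices are independent, and we include them in the configuration. The world lines now close into cycles, and the length of a cycle is the number of times it crosses time $0$.

Call a cycle \emph{resting} if it contains no jump, and \emph{moving} otherwise. Let $X$ be the number of particles on moving cycles.

Let $\nu$ be the measure on single histories with density $W$ with respect to the times of the events, and let $|\sigma|$ be the number of events. Then $z(r)=\int r^{|\sigma|}d\nu$. Put $\Prob_1=r_\mu^{|\sigma|}\nu/z(r_\mu)$.

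Suppose that $\sigma\ge q$ at all times and $\sigma(0)=n$. A given set of $q$ particles never leaves with probability $\prod(k-q)/k$, the product being over departures. It then forms one cycle with probability $(q-1)!(n-q)!/n!$. So the mean number of particles on resting $q$-cycles is $\prod(k-q)/k$. This factor turns $W(\sigma)$ into the weight of $\sigma-q$ for the energy $E(\,\cdot+q)$, and hence its $\Prob_1$-mean is $c(q)$. Thus $\rl$ is the $\Prob_1$-mean number of particles that are not on resting cycles. It is positive exactly when $r_\mu>0$.

\subsection{Some Preliminaries}
Constants $C,c>0$ depend only on $d,\beta,\mu,\lambda$ unless we say otherwise. Write $Z(\tilde H)=\Tr e^{-\beta\tilde H}$. Let $H_U$ be $H$ with the sites outside $U$ kept empty, and put $Z_U=Z(H_U)$. The Gibbs states of all these systems have non-negative matrix elements in the occupation basis. We often use the convexity inequality
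\begin{equation}\label{e:convex}
\beta\la B\ra_{\tilde H}\le\ln Z(\tilde H-B)-\ln Z(\tilde H)\le\beta\la B\ra_{\tilde H-B}.
\end{equation}

Let $\beta/\delta$ be an integer and $\Delta_j=[j\delta,(j+1)\delta)$. Multiplying a hopping term by $\theta$ during $\Delta_j$ multiplies \eqref{e:weight} by $\theta$ for each corresponding jump. If $H_j$ is the resulting Hamiltonian on $\Delta_j$, H\"older's inequality gives
\begin{equation}\label{e:holder}
\Tr\prod_je^{-\delta H_j}\le\prod_jZ(H_j)^{\delta/\beta}.
\end{equation}

Let $m=m(d)\ge4$ be the integer fixed in Lemma \ref{l:poincare}. Given $0<\xi\le\frac12$, choose $J$ with $\xi L/2m\le\ell/m^J\le\xi L/2$. Cut each coordinate circle into $m^J$ intervals whose lengths differ by at most one. This divides $\Lambda$ into \emph{blocks}, indexed by $\{1,\dots,m^J\}^d$. For large $L$, any two sites in equal or adjacent blocks are within range.

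\begin{lemma}\label{l:apriori}
Let $U\subset\Lambda$ and $u_x\le2$. Let $\cK_{xy}$ be symmetric operators on the sites $x,y$, with matrix elements between $0$ and those of $t_{xy}(a_x^*a_y+a_y^*a_x)$. In the Gibbs state of
\[
\tilde H=\sum_{x\in U}\bigl(E(n_x)-u_xn_x\bigr)+\sum_{\{x,y\}\subset U}\bigl(t_{xy}(n_x+n_y)-\cK_{xy}\bigr)
\]
we have $\la n_x^2\ra\le C$ and $\la\cK_{xy}\ra\le Ct_{xy}$.
\end{lemma}
\begin{proof}
The terms of the second sum are non-negative operators, so the first bound implies the second. Let $H'$ arise from $\tilde H$ by dropping all terms that contain $x$. Put $B=2n_x+\frac\lambda2n_x(n_x-1)$, or $B=2n_x$ for hard cores. Then $Z(\tilde H-B)\le CZ(H')$. The trial state with $x$ empty gives
\[
\ln Z(\tilde H)\ge\ln Z(H')-\beta\sum_yt_{xy}\la n_y\ra_{H'} .
\]
By \eqref{e:convex}, $\la B\ra\le C_0+\max_y\la n_y\ra_{H'}$. Induction on $|U|$ gives $\la n_x\ra\le C_0$ and $\la B\ra\le2C_0$.
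\end{proof}

Switching off the hopping at a set $S$ of sites and using \eqref{e:convex}, we obtain
\begin{equation}\label{e:remove}
Z_{\Lambda\setminus S}\le Z_\Lambda\le e^{C|S|}Z_{\Lambda\setminus S}.
\end{equation}
This remains true when the hopping is weakened as in the lemma.

\begin{lemma}\label{l:events}
Fix $\xi$ and $\bar\kappa$, and let $L$ be large. Let $S$ contain at most four sites of each block. For $x\in S$ let $1\le\kappa_x\le\bar\kappa$, and let $N_x$ count the events at $x$ during a union $I_x$ of intervals $\Delta_j$. Then
\[
\Ex\prod_{x\in S}\kappa_x^{N_x}\le\exp\Bigl(C\sum_{x\in S}|I_x|\kappa_x^{4/3}\Bigr).
\]
In particular $\Ex\,2^{|\sigma_x|}\le C$.
\end{lemma}
\begin{proof}
Put $\kappa_y=1$ off $S$. By \eqref{e:holder} it suffices to show that replacing $t_{xy}$ by $\kappa_x\kappa_yt_{xy}$ raises $\ln Z$ by at most $C\sum_S\kappa_x^{4/3}$. For $x\in S$ and $y\notin S$ use
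\[
\kappa_x(a_x^*a_y+a_y^*a_x)\le\kappa_x^{2/3}n_x+\kappa_x^{4/3}n_y .
\]
For large $L$ the hopping inside $S$ is at most $\sum_Sn_x$, and $v_y:=\sum_{x\in S}t_{xy}\kappa_x^{4/3}\le1$. The new Hamiltonian is therefore at least
\[
\sum_{x\in S}\bigl(E(n_x)-2\kappa_x^{2/3}n_x\bigr)+H_{\Lambda\setminus S}-\sum_{y\notin S}v_yn_y .
\]
Each term of the first sum adds at most $C\kappa_x^{4/3}$ to $\ln Z$. The last sum adds at most $C\sum_yv_y$, by \eqref{e:convex} and Lemma \ref{l:apriori}.
\end{proof}

\section{The Short Cycle Density}\label{s:short}
\summary{We show that typical sites have independent histories with the single-site law. No source term is needed, because an upper bound on the probability of every history is enough.}

In this section $r=r_\mu$, $\xi=L^{-1/2}$, and limits are taken along a sequence as in Theorem \ref{t:main}. Let $Y$ be the number of sites that are empty at all times. For fixed $k_0$ put $A_b=|b|^{-1}\sum_{x\in b}a_x\one(n_x\le k_0)$.

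\begin{lemma}\label{l:static}
We have $\limsup\Ex(Y/V)^2\le z(r)^{-2}$, and the bound of Theorem \ref{t:main}(c) holds. If $b$ is the block of a uniform site, then for every $k$ the means of $\la(A_b^*A_b)^k\ra$ and $\la(A_bA_b^*)^k\ra$ have upper limit at most $r^{2k}$.
\end{lemma}
\begin{proof}
We use the de Finetti method \cite{FSV}; see \cite{FPP} for a ground state version at large coordination number. Give each site one extra state of Boltzmann weight $s\ge0$, which takes no part in the hopping. The partition function becomes
\[
Z^{(s)}=\sum_Ss^{|S|}Z_{\Lambda\setminus S}=Z_\Lambda\,\Ex(1+s)^Y ,
\]
and Lemma \ref{l:apriori} still bounds $\la n_x^2\ra$. Let $\omega_k$ be the averaged state of $k$ distinct random sites of $b$.

Let $\mathsf P$ be the matrix that averages over blocks. The absolute row sums of $t-\mathsf Pt\mathsf P$ are at most $C\xi$, so $t\le\mathsf P+C\xi$. By strong subadditivity and concavity, the entropy per site is at most $\mathcal S(\omega_k)/k$. Hence
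\[
V^{-1}\ln Z^{(s)}\le\mathcal S(\omega_k)/k-\beta\omega_1(E)+\beta\omega_2(a_1^*a_2)+o(1).
\]
The bound on $\la n_x^2\ra$ gives compactness. Along a subsequence the Hudson--Moody theorem \cite{HM} yields $\omega_k\to\int\chi^{\otimes k}\mathcal M(d\chi)$ for all $k$, and $\omega_2(a_1^*a_2)\to\int|\chi(a)|^2d\mathcal M$. The first two terms on the right form a negative relative entropy, up to a constant, so they are upper semicontinuous. The mean entropy is affine. Letting $k\to\infty$ we get
\begin{equation}\label{e:finetti}
\limsup V^{-1}\ln Z^{(s)}\le\int\bigl[\mathcal S(\chi)-\beta\chi(E)+\beta|\chi(a)|^2\bigr]d\mathcal M .
\end{equation}
By the Gibbs variational principle the bracket is at most $\ln(z(u)+s)-\beta u^2$ with $u=|\chi(a)|$. Let $\psi(s)$ be the maximum of this over $u$.

The product of the Gibbs states $\chi_r$ of $h_0(r)$ shows that $\ln Z_\Lambda\ge V\psi(0)$. So for $s=0$, Lemma \ref{l:unique} forces $\mathcal M$ to live on the gauge rotations of $\chi_r$. The matrix elements of $\chi_r$ are non-negative, whence $|\chi(a\one(n\le k_0))|\le|\chi(a)|=r$. This gives the moment bounds. It also gives the bound on the condensate, since $\mathsf P$ dominates the projection onto constants.

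Finally, $\limsup V^{-1}\ln\Ex(1+s)^Y\le\psi(s)-\psi(0)$, and $\psi'(0+)=1/z(r)$ by Lemma \ref{l:unique}. Chebyshev's inequality with small $s$ shows that $\Prob(Y/V>1/z(r)+\eta)\to0$ for all $\eta>0$.
\end{proof}

\begin{proposition}\label{p:local}
Let $x,y$ be independent uniform sites. For every measurable set of pairs of histories, the probability that it contains $(\sigma_x,\sigma_y)$ tends to its measure under $\Prob_1\otimes\Prob_1$.
\end{proposition}
\begin{proof}
We may assume that $x\ne y$, that no jump joins them, and that every jump at $x$ or $y$ has level at most $k_0$ at its other end. By Lemmas \ref{l:apriori} and \ref{l:events} and translation invariance, the discarded probability has an upper limit which vanishes as $k_0\to\infty$.

Let $\mathsf g$ be the Gibbs density matrix of $H_{\Lambda\setminus\{x,y\}}$. On the remaining event, $(\sigma_x,\sigma_y)$ has density $\Gamma Z_{\Lambda\setminus\{x,y\}}/Z_\Lambda$ with respect to $\nu\otimes\nu$. Here $\Gamma$ is a time-ordered expectation in $\mathsf g$, with one operator for each of the $p$ events. An arrival at $x$ contributes $\sum_ut_{xu}a_u\one(n_u\le k_0)$ and a departure contributes the adjoint; likewise for $y$.

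Entry by entry, this operator is at most $1+C\xi$ times a convex combination of the $A_b$. So $\Gamma$ is at most $(1+C\xi)^p$ times an average of traces
\[
\Tr[B_1\mathsf g^{s_1}\cdots B_p\mathsf g^{s_p}],\qquad s_i>0,\quad\textstyle\sum_is_i=1,
\]
where each $B_i$ is some $A_b$ or $A_b^*$, with $x$ and $y$ omitted.

Let $\Pi_i$ be the spectral projection of $B_i^*B_i$ on $((r+\eta)^2,\infty)$, and split $B_i=B_i(1-\Pi_i)+B_i\Pi_i$. H\"older's inequality bounds the trace by
\[
(r+\eta)^p+C(p,k_0)\sum_i\|\Pi_i\mathsf g^{s_i}\|_{1/s_i}.
\]
For $s\le\frac12$ the Araki--Lieb--Thirring inequality \cite{Ara} gives $\|\Pi\mathsf g^s\|_{1/s}\le(\Tr\Pi\mathsf g)^s$. For $s>\frac12$ H\"older's inequality gives the bound $(\Tr\Pi\mathsf g)^{1/2}$.

By \eqref{e:remove}, the entries of $\mathsf g$ are at most $C$ times those of the Gibbs state of $H$. Chebyshev's inequality and Lemma \ref{l:static} show that the average of $\Tr\Pi_i\mathsf g$ over sites and blocks has upper limit at most $C(r/(r+\eta))^{2k}$. Since $k$ is arbitrary, this average tends to $0$.

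The mean of $Z_{\Lambda\setminus\{x,y\}}/Z_\Lambda$ is $\Ex(Y/V)^2+o(1)$. So for a set of histories with bounded occupation and boundedly many events, dominated convergence shows that the upper limit of its probability is at most its measure under $\Prob_1\otimes\Prob_1$. By Lemmas \ref{l:apriori} and \ref{l:events} this extends to all sets. Applying it to the complement gives convergence.
\end{proof}

The resting cycles at a site depend only on its history and on independent choices, and they hold at most $n_x(0)$ particles. The proposition and the bound $\la n_x^2\ra\le C$ therefore give a law of large numbers.

\begin{corollary}\label{c:lln}
In $L^1$ we have $N/V\to\rho$ and $X/V\to\rl$, and the density on resting $q$-cycles tends to $c(q)$.
\end{corollary}

\section{Random Routing on a Directed Graph}\label{s:route}
\summary{At each vertex of a directed graph we match the incoming and outgoing edges uniformly. If the graph contains a thick lattice of dimension at least three, with sparse defects, then almost every edge lies on a circuit through one given vertex.}

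\subsection{Two Lemmas on Returns}
Let $G$ be a finite directed multigraph whose in-degree and out-degree agree at every vertex. Write $e^-$ and $e^+$ for the tail and head of an edge $e$. A \emph{routing} is a bijection from incoming to outgoing edges at each vertex. We choose these bijections uniformly and independently, which splits the edges into circuits.

Given a set $P$ of edges, called \emph{pins}, let $K_P$ be the union of the circuits that avoid $P$. Every pin has a \emph{next pin} along its circuit, possibly itself. The next two lemmas adapt Lemmas 2.1 and 2.3 of \cite{Kli}, which go back to \cite{OAI}. We include the proofs.

\begin{lemma}\label{l:negative}
Let $S\subset P$, and let $\Omega_e$ be the event that the next pin after $e$ is in $S$. Then $\Prob(\bigcap_{e\in S}\Omega_e)\le\prod_{e\in S}\Prob(\Omega_e)$.
\end{lemma}
\begin{proof}
A uniform permutation of $k$ objects is a product of independent transpositions, each applied with some probability. Indeed, permute the first $k-1$ objects uniformly, and then move the last to a uniform place by adjacent exchanges. So we may replace each vertex by a network of independent switches $\zeta_u$, each with two entrances and two exits.

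Let $\Gamma_1,\Gamma_2,\dots$ be the paths from the edges $e_1,e_2,\dots$ of $S$ to their next pins. Put $\Omega=\bigcap_e\Omega_e$ and $\mathbb Q=\Prob(\,\cdot\mid\Omega)$. Reveal $\Gamma_i$ one switch at a time. By the chain rule for relative entropy,
\[
-\ln\Prob(\Omega_{e_i})\le\sum_p\mathbb Q(p)\operatorname{Ent}\bigl(\mathbb Q(\zeta_u\in\cdot\mid p)\bigr).
\]
Here $p$ runs over the initial pieces of $\Gamma_i$ that end at a switch $u$ not met earlier in $p$, and the entropy is relative to the original law of $\zeta_u$.

Split the event $p$ according to whether $u$ lies on one of $\Gamma_1,\dots,\Gamma_{i-1}$. If it does, that path uses the other entrance, and changing $\zeta_u$ merely exchanges the two continuations. This preserves $p$, $\Omega$ and the case in question, so $\zeta_u$ has its original law. If it does not, split further according to the values of $\Gamma_1,\dots,\Gamma_{i-1}$.

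By convexity the splitting can only increase the sum. The terms that remain are those of the chain rule for revealing $\Gamma_i$ after $\Gamma_1,\dots,\Gamma_{i-1}$. Their total over $i$ is at most the relative entropy of $\mathbb Q$, which is $-\ln\Prob(\Omega)$.
\end{proof}

\begin{lemma}\label{l:markov}
Let $S\subset P$ and condition on $K_P=K$. Consider the Markov walk that leaves each vertex by a uniform edge of $G-K$. Let $h(u)$ be the probability that the first pin it uses, starting at $u$, is in $S$; put $h=0$ at isolated vertices. Then $\Omega_e$ has conditional probability $h(e^+)$ for every $e\in P$, and
\begin{equation}\label{e:energy}
\sum_{e\in P}h(e^+)^2\le|S|,\qquad\sum_{e\notin K}\bigl(h(e^+)-h(e^-)\bigr)^2\le2|S| .
\end{equation}
\end{lemma}
\begin{proof}
The conditioned routing of $G-K$ is a uniform routing, conditioned to have no circuit that avoids $P$. Let $\Pi$ be the permutation matrix of an unconditioned uniform routing of $G-K$. Its mean $\bar\Pi$ is the transition matrix of the walk on edges. The mean of any minor of $\Pi$ is the same minor of $\bar\Pi$. Indeed, both factorise over vertices, a factor of size at least two has mean zero by symmetry, and the blocks of $\bar\Pi$ have rank one.

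Let $O$ be the set of edges of $G-K$ that are not pins. For pins $e,f$ put
\[
\Theta=\det(I-\Pi_{OO}),\qquad
\Theta_{ef}=-\det\begin{pmatrix}I-\Pi_{OO}&-\Pi_{Of}\\-\Pi_{eO}&-\Pi_{ef}\end{pmatrix}.
\]
Both are linear combinations of minors, and both vanish if some circuit avoids $P$. Otherwise $\Theta=1$, and $\Theta_{ef}$ indicates that $f$ is the next pin after $e$. The conditional probability of this is therefore
\[
\Ex\Theta_{ef}/\Ex\Theta=\bar\Pi_{ef}+\bar\Pi_{eO}(I-\bar\Pi_{OO})^{-1}\bar\Pi_{Of},
\]
which is its probability for the walk.

Put $\hat h=1$ on $S$, $\hat h=0$ on $P\setminus S$, and $\hat h(e)=h(e^+)$ on $O$. Then $h(u)$ is the mean of $\hat h$ over the edges leaving $u$. As the degrees are balanced, $\sum h(e^-)^2=\sum h(e^+)^2$ on $G-K$. It follows that
\[
\sum_{e\notin K}\bigl(\hat h(e)-h(e^-)\bigr)^2+\sum_{e\in P}h(e^+)^2=|S| .
\]
To deduce \eqref{e:energy}, bound $(h(e^+)-h(e^-))^2$ by $h(e^+)^2+h(e^-)^2$ on $P\setminus S$ and by $1$ on $S$.
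\end{proof}

\subsection{A Lattice with Defects}
A \emph{link} is a set of $w$ edges with the same tail and the same head. Suppose that some elements $b$ of $\{1,\dots,m^J\}^d$, again called blocks, are declared \emph{sound}. We assume:
\begin{itemize}
\item each sound $b$ owns between $1$ and $M$ links, and all these links are disjoint;
\item ignoring directions, the links of $b$ form a connected graph, with vertex set $V_b$;
\item $V_b\cap V_{b'}\neq\emptyset$ for adjacent sound blocks.
\end{itemize}
In the rest of this section $C$ depends only on $d$ and $M$.

Partition the index set into \emph{$j$-cubes} of side $m^j$, $0\le j\le J$. For $j\ge1$ each has $m^d$ children. A $0$-cube is \emph{damaged} if it is not sound, and a larger cube is damaged if at least two of its children are. A block is \emph{regular} if no cube containing it is damaged.

Now let $K$ be a set of edges. A $0$-cube is \emph{bad} if it is damaged or if one of its links has more than half of its edges in $K$. A larger cube is bad if it is damaged or has at least three bad children. A block is \emph{open} if no cube containing it is bad.

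A family of blocks, with repetitions allowed, is \emph{thin} if each $j$-cube contains at most $4^{j+1}$ of its members. A set of link edges is thin if the family of their owners is.

\begin{lemma}\label{l:poincare}
Let $d\ge3$ and let $m=m(d)$ be large enough. Let $f$ be a function on the vertices, and $\cD=\sum_{e\notin K}(f(e^+)-f(e^-))^2$. There is a number $\bar f$ such that, for every thin family $(b_i)_{i\in I}$ of open blocks and all $u_i\in V_{b_i}$,
\[
\Bigl|\sum_{i\in I}(f(u_i)-\bar f)\Bigr|\le C\sqrt{|I|\,\cD/w}.
\]
\end{lemma}
\begin{proof}
Call a cube good if it is not bad. Let $\cD_B$ be the part of $\cD$ that comes from links owned by blocks in $B$. For a good block $b$, the oscillation of $f$ on $V_b$ is at most $\sqrt{2M\cD_b/w}$. Let $f_b$ be one of its values there. For a larger good cube $B$, give each bad child the value of an adjacent good child, and let $f_B$ be the mean over all children.

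We claim that adjacent good $j$-cubes satisfy
\begin{equation}\label{e:adjacent}
|f_B-f_{B'}|^2\le\frac{4M}w\,16^{-j}(\cD_B+\cD_{B'}).
\end{equation}
For $j=0$ this holds because $V_B$ and $V_{B'}$ meet. For $j\ge1$ the children of $B$ and $B'$ form a grid of size $2m\times m^{d-1}$. Averaging along its $m^{d-1}$ long lines shows that $|f_B-f_{B'}|^2$ is at most $2m^{2-d}$ times the sum of the squared differences over the edges of the grid.

At most $8d$ of these edges touch a bad child. For each of them, the two values belong to good children that are joined by a path of good children of length at most $2\cdot4^d$. Indeed, a cube of $4^d$ children is a $d$-connected graph, so it stays connected when two children are deleted. Two such cubes facing each other across the common face are joined by at least $16$ edges, of which at most four are lost.

So the sum is at most a constant, depending only on $d$, times the sum over edges between good children. By induction we gain a factor $C_dm^{2-d}$ at each level. Choosing $m$ to make this at most $1/16$ proves \eqref{e:adjacent}.

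The good children of a good $j$-cube $B$ are connected. So each of them, say $B_1$, satisfies $|f_{B_1}-f_B|^2\le C16^{-j}\cD_B/w$. Let $\bar f$ be the value of the top cube, and telescope $f(u_i)-\bar f$ along the cubes containing $b_i$. If $B$ contains $n_B$ members of the family, level $j$ contributes at most
\[
C4^{-j}\sum_Bn_B\sqrt{\cD_B/w}\le C4^{-j}\sqrt{4^{j+1}|I|\,\cD/w}.
\]
This is summable in $j$.
\end{proof}

\subsection{Reaching a Given Vertex}
\begin{proposition}\label{p:route}
Let $d\ge3$, $\eps\le\eps_0(d,M)$ and $w\ge\eps^{-12}$. Suppose that at least half of the blocks are regular, and let $v$ be the head of a link of a regular block. Let $e$ be an edge with $e^+\in V_b$ for a regular $b$, and let $f$ be any edge, possibly $e$. Take as pins $e$, $f$ and all edges entering $v$. Then $f$ is the next pin after $e$ with probability at most $\eps$.
\end{proposition}
\begin{proof}
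All pin sets below contain the edges entering $v$. Let $\mathcal R$ be the set of link edges owned by regular blocks. We shall prove, for every pin set $A$,
\begin{equation}\label{e:hyp}
\Prob(b\text{ is not open for }K_A)\le\eps^3\qquad\text{for every regular }b .
\end{equation}

\emph{Consequences of \eqref{e:hyp}.} Suppose it holds for $P$, and let $S\subset P$. We apply Lemma \ref{l:poincare} to the function $h$ of Lemma \ref{l:markov}. By \eqref{e:energy}, $wh(v)^2\le|S|$. So if $e\in P$ has its head in $V_b$ with $b$ regular,
\begin{equation}\label{e:one}
\Prob(\Omega_e)\le2\eps^3+C\sqrt{|S|/w}.
\end{equation}
With $S=\{f\}$ this will give the proposition.

Next suppose that $S\subset\mathcal R$ is thin, and that $P$ contains a thin set $T\subset\mathcal R$. With probability at least $1-2\eps^3$, half of $T$ is owned by open blocks. In that case \eqref{e:energy} and Lemma \ref{l:poincare}, applied to this part of $T$, give $\bar h\le C\sqrt{|S|/|T|}$. Applying the lemma to the part of $S$ owned by open blocks, we get
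\begin{equation}\label{e:many}
\frac1{|S|}\sum_{e\in S}\Prob(\Omega_e)\le3\eps^3+C/\sqrt w+C\sqrt{|S|/|T|}.
\end{equation}

\emph{The induction.} Assume \eqref{e:hyp} for all sets strictly containing $A$. Let $S\subset\mathcal R$ be non-empty. If $S\subset K_A$, then $S$ is disjoint from $A$, and for the pins $A\cup S$ all the events $\Omega_e$, $e\in S$, occur. Lemma \ref{l:negative} and \eqref{e:one} give
\begin{equation}\label{e:small}
\Prob(S\subset K_A)\le\bigl(2\eps^3+C\sqrt{|S|/w}\bigr)^{|S|}.
\end{equation}
Let $\varphi$ be the fraction of $\mathcal R$ that lies in $K_A$. Sampling four edges gives $\Ex\varphi^4\le C\eps^{12}+6/w$, so
\begin{equation}\label{e:phi}
\Prob(\varphi>\eps^2)\le C\eps^4 .
\end{equation}

We claim that every thin $S\subset\mathcal R$ with $|S|\le4\cdot2^J$ satisfies
\begin{equation}\label{e:large}
\Prob(S\subset K_A,\ \varphi\le\eps^2)\le(C\eps)^{|S|}.
\end{equation}
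For $|S|\le\eps^2w$ this follows from \eqref{e:small}. Otherwise draw $t=\lceil|S|/\eps^2\rceil$ independent uniform edges of $\mathcal R$, and call their set $T$. At any stage at most $t/4^{j+1}$ of the $j$-cubes are full. A new edge therefore repeats an old one or spoils thinness with probability at most
\[
C\sum_{j\le J}t\,4^{-j}m^{d(j-J)}\le Ct4^{-J}\le\frac C{\eps^4w}\le\eps^2 .
\]
So when $\varphi\le\eps^2$, the set $T$ is thin, has $t$ elements and avoids $K_A$ with probability at least $(1-2\eps^2)^t\ge e^{-C|S|}$. In that event $K_{A\cup T}=K_A$. Hence the left side of \eqref{e:large} is at most $e^{C|S|}\max_T\Prob(S\subset K_{A\cup T})$, the maximum being over thin sets of size $t$. Lemma \ref{l:negative}, \eqref{e:many} and the inequality of the means now give \eqref{e:large}.

Let $b$ be regular and suppose that the $j$-cube containing it is bad. A cube that is bad but undamaged, and larger than a block, has two children that are bad but undamaged. Descending, we find a binary tree with $2^j$ leaves. Each leaf is a regular block with a link more than half in $K_A$. There are at most $(m^{2d}M)^{2^j}$ choices of tree and links.

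Choose four distinct edges at random in each of these links. They form a thin set, which lies in $K_A$ with probability at least $32^{-2^j}$. By \eqref{e:large} and \eqref{e:phi},
\[
\Prob(b\text{ is not open for }K_A)\le C\eps^4+\sum_{j\ge0}(C\eps^4)^{2^j}\le\eps^3 .
\]
The constants do not depend on $A$ or $\eps$, so the induction is complete.
\end{proof}

\section{The Graph of Free Jumps}\label{s:free}
\summary{We find a uniform routing inside the world-line measure. In the condensed phase we show that its graph satisfies the assumptions of the previous section.}

Assume $r=r_\mu>0$. Fix $\xi$, a maximal level $k_0$ (with $k_0=1$ for hard cores), and $\delta$. In this section constants may depend on $\xi$ and $k_0$, but not on $\delta$. We take $L$ large in terms of all three.

\subsection{Reconnecting the Jumps}
Each time lies in two of the windows $[(i-1)\delta,(i+1)\delta)\cap[0,\beta)$, where $0\le i\le\beta/\delta$. The \emph{index} of a departure is the even one of the two values of $i$, and that of an arrival is the odd one. An event is \emph{isolated} if every other event at its site has an index differing from its own by at least two.

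A jump from block $b$ to block $b'$ is \emph{free} if both its events are isolated and have level at most $k_0$, and every site of $b$ is within range of every site of $b'$. A \emph{cell} is the set of all events of free jumps with a given block, level and index.

Suppose we permute the assignment of the events of a cell to their jumps. Each jump keeps its time and its other end, and each event keeps its site and takes the time of its new jump. By isolation, the order of the events at every site is unchanged, and no jump acquires two ends at one site. Levels, indices, freeness and the factors $t_{xy}$ are unchanged as well. The events of a cell of level $k$ enter $\sum_x\int E(n_x)d\tau$ only through $\pm(E(k)-E(k-1))$ times the sum of their times. So the weight \eqref{e:weight} is \emph{exactly} invariant.

Condition on the orbit of the configuration under all these permutations, keeping the list choices attached to the sites and events. Define a graph $G$ whose vertices are the cells. Each free jump is an edge from its departure cell to its arrival cell. Each piece of world line from the arrival of a free jump to the next departure of a free jump is also an edge, which we call a \emph{strand}.

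The orbit determines $G$ and the particles on each strand. Given the orbit, the configuration is a uniform routing of $G$. Its circuits are the cycles that contain a free jump.

\subsection{Counting the Jumps}
A \emph{class} is an unordered pair $\{(b,k),(b',k')\}$, where $b,b'$ are equal or adjacent blocks and $k,k'\le k_0$. A jump belongs to it if one of its events has level $k$ in $b$ and the other has level $k'$ in $b'$. Multiplying the hopping terms of a class by a constant keeps the Hamiltonian symmetric.

\begin{lemma}\label{l:class}
There is a $\theta<1$ with the following property. If the classes are multiplied by arbitrary factors in $[\theta,1]$, the mean number of jumps in every class is at least $cD$.
\end{lemma}
\begin{proof}
Here $H$ and $Z$ refer to the modified system. Fix the class. For a large constant $R$, let $Q$ be a box made of blocks, containing $b$ and $b'$, with sides between $RL$ and $(R+1)L$. If the torus is too small for this, take $Q=\Lambda$.

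Choose a cyclic sequence $b_1,\dots,b_p$ of bounded length, with consecutive terms equal or adjacent, which visits all blocks of $Q$ and contains the step from $b$ to $b'$ twice. Let $S=\{y_1,\dots,y_p\}$ with distinct sites $y_i\in b_i$. Put $Q'=Q\setminus S$, and let $\la\,\cdot\,\ra'$ be the Gibbs state of $H_{\Lambda\setminus S}$.

\emph{Step 1: some block is coherent.} By Lemma \ref{l:unique}, $g:=\ln z(r)-\beta r^2-\ln z(0)>0$. The product of the states $\chi_r$ gives
\[
\ln Z_{Q'}\ge|Q'|\bigl(\ln z(r)-2\beta r^2\bigr)+\beta\theta r^2\sum_{x,y\in Q'}t_{xy}\ge|Q'|\bigl(\ln z(0)+g/2\bigr),
\]
if $\theta$ is close to $1$ and $R$ is large. So switching off all hopping that touches $Q'$ lowers $\ln Z_{\Lambda\setminus S}$ by at least $g|Q'|/2$. By \eqref{e:convex}, this hopping has mean at least $g|Q'|/2\beta$. By Lemma \ref{l:apriori}, the part that leaves $Q$ has mean at most $C|Q|/R$. For large $R$ we conclude that $\sum_{x,y\in Q'}\la a_x^*a_y\ra'\ge cD^2$. The Schwarz inequality then gives an $i$ such that
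\[
A=\sum_{x\in b_i\setminus S}a_x\quad\text{satisfies}\quad\la A^*A\ra'\ge cD^2 .
\]

\emph{Step 2: coherence persists in time.} Write $H'=H_{\Lambda\setminus S}$, and let $\cK_y$ be its hopping at $y$. Entry by entry, $[H',a_y]\le|1-\mu|a_y+a_y\cK_y$. Lemma \ref{l:apriori} thus gives $\la A^*[H',A]\ra'\le CD^2$. By Jensen's inequality in the eigenbasis of $H'$, for $0\le s\le\beta$,
\[
\frac{\Tr[e^{-(\beta-s)H'}A^*e^{-sH'}A]}{Z_{\Lambda\setminus S}}
\ge\la A^*A\ra'\exp\Bigl(-s\frac{\la A^*[H',A]\ra'}{\la A^*A\ra'}\Bigr)\ge cD^2 .
\]

\emph{Step 3: an excursion through $S$.} Consider the configurations whose only jumps at $S$ are, in this order,
\[
b_i\setminus S\to y_i\to y_{i+1}\to\dots\to y_{i-1}\to b_i\setminus S .
\]
One of these is a step $y_h\to y_{h+1}$ from $b$ to $b'$. Require the occupation at time $0$ to be $k-1$ at $y_h$, $k'-1$ at $y_{h+1}$, and $0$ on the rest of $S$. That step then belongs to our class.

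There are $p+1$ jumps, each carrying a factor of at least $\theta/D$. By Step 2 and \eqref{e:remove}, these configurations have probability at least $cD^{1-p}$. There are at least $cD^p$ choices of $S$. A configuration with a marked jump arises from boundedly many of them, since the chain is recovered by following the jumps. Summing over $S$ proves the lemma.
\end{proof}

Assign to the block $b$ the classes $\{(b,k),(b,k')\}$, and the classes $\{(b,1),(b',1)\}$ where $b'$ is $b$ plus a unit coordinate vector. Call $b$ \emph{sound} if each of these has at least $2w$ free jumps in every $\Delta_j$.

The free jumps of a class in $\Delta_j$ join at most two ordered pairs of cells, so they contain a link. The classes $\{(b,k),(b,k)\}$ connect the cells of consecutive indices. The other classes connect different levels and adjacent blocks. So the assumptions of Section \ref{s:route} hold with $M=(k_0^2+d)\beta/\delta$, and $V_b$ contains all cells of a sound block $b$.

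\begin{proposition}\label{p:sound}
Let $\eta>0$. If $\delta$ is small enough, then for every $w$ and all large $L$,
\[
\Prob(\text{no block of }F\text{ is sound})\le\eta^{|F|}\qquad\text{for every set $F$ of blocks}.
\]
\end{proposition}
\begin{proof}
Multiply any $n$ classes by a common factor, and lower it from $1$ to $\theta$. By Lemma \ref{l:class}, $\ln Z$ falls by at least $cDn$. Let $\mathcal F$ be a set of pairs, each consisting of a class and an interval $\Delta_j$, and let $N_{\mathcal F}$ be their total number of jumps. Then \eqref{e:holder} gives $\Ex\theta^{N_{\mathcal F}}\le e^{-c\delta D|\mathcal F|}$. Call a pair \emph{poor} if it has fewer than $c_1\delta D$ jumps. For small $c_1$ it follows that
\begin{equation}\label{e:poor}
\Prob(\text{all pairs of }\mathcal F\text{ are poor})\le e^{-c\delta D|\mathcal F|}.
\end{equation}

If an event in $\Delta_j$ is not isolated, its site has at least two events in $\Delta_{j-2}\cup\dots\cup\Delta_{j+2}$. Let $N_x$ count the events at $x$ in this union. Call $b$ \emph{crowded} if, for some $j$,
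\[
\sum_{x\in b}N_x\one(N_x\ge2)>c_1\delta D/4 .
\]
With $\kappa=\delta^{-3/4}\ge2$ we have $N_x\one(N_x\ge2)\le2\delta^{3/2}\kappa^{N_x}$. So a crowded block has $|b|^{-1}\sum_{x\in b}\kappa^{N_x}\ge c\delta^{-1/2}$.

Fix a value of $j$ for each block of a set $F'$. Expand the product of the fourth powers of these averages, and apply Lemma \ref{l:events}. Four distinct sites in a block give a factor at most $C$, because $\delta\kappa^{4/3}=1$. Quadruples with a repeated site give a factor bounded independently of $L$, and they form a fraction $O(1/D)$. So the product has mean at most $C^{|F'|}$. By Markov's inequality, and summing over the choices of $j$,
\begin{equation}\label{e:crowded}
\Prob(\text{all blocks of }F'\text{ are crowded})\le\bigl(C\delta^2\cdot\beta/\delta\bigr)^{|F'|}.
\end{equation}

A pair that is not poor, and whose blocks are not crowded, has at least $c_1\delta D/2\ge2w$ free jumps. So if no block of $F$ is sound, there are two possibilities. Either half of the blocks of $F$ own a poor pair, or at least $|F|/(2d+2)$ blocks are crowded among a given set of at most $(d+1)|F|$. By \eqref{e:poor} and \eqref{e:crowded} the probability is at most
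\[
2^{|F|}\bigl(Me^{-c\delta D}\bigr)^{|F|/2}+2^{(d+1)|F|}(C\delta)^{|F|/(2d+2)} .
\]
Take $\delta$ small and then $L$ large.
\end{proof}

\section{The Long Cycle Density}\label{s:long}
\summary{One cell cuts almost all of the moving cycles into short arcs and permutes these uniformly. This proves the main theorem.}

\begin{proof}[Proof of Theorem \ref{t:main}]
Part (c) was proved in Section \ref{s:rep} and Lemma \ref{l:static}. The squared lengths of the resting cycles sum to at most $\sum_xn_x(0)^2$, whose mean is $O(V)$. They can therefore be ignored in (b). If $r_\mu=0$, everything now follows from Corollary \ref{c:lln}. Let $r_\mu>0$ and fix a small $\gamma>0$.

\emph{Choice of parameters.} By Lemma \ref{l:apriori}, the mean number of jumps between pairs of blocks that are not wholly within range is at most $C\xi V$. By Proposition \ref{p:local} and Lemma \ref{l:events}, the mean number of events at a site that are not isolated, or have level above $k_0$, tends to its value under $\Prob_1$. That value vanishes as $k_0\to\infty$ and $\delta\to0$. So we can fix $\xi$ and $k_0$ such that, for all small $\delta$ and then all large $L$, at most $\gamma V$ jumps are not free on average.

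A damaged $j$-cube contains a binary tree of $2^j$ blocks that are not sound, and there are at most $m^{2d2^j}$ such trees. By Proposition \ref{p:sound} we can fix $\delta$ so that each block fails to be regular with probability at most $\sum_j(m^{2d}\eta)^{2^j}\le\gamma$. This fixes $M$. Take $\eps=\min(\gamma,\eps_0(d,M))$ and $w=\lceil\eps^{-12}\rceil$.

With probability at least $1-2\gamma$, half of the blocks are regular. In that case choose $v$ as in Proposition \ref{p:route}, as a function of the orbit.

\emph{Almost all moving particles reach $v$.} Call a particle on a moving cycle \emph{typical} if its site at time $0$ is in a regular block and its next jump is free. Such a particle lies on a strand whose head is a cell of that block. By the Schwarz inequality and Lemma \ref{l:apriori}, the mean number of other particles on moving cycles is at most $C\sqrt\gamma\,V$. Here and below $C$ does not depend on $\gamma$.

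The passages through $v$ cut the circuits that visit $v$ into $g\ge w$ arcs. Let $U_1,\dots,U_g$ be the numbers of typical particles on them, and let $U=\sum_iU_i$. If fewer than half of the blocks are regular, put $U=0$. Proposition \ref{p:route} with $f=e$ gives
\begin{equation}\label{e:mass}
\Ex(X-U)\le C\sqrt\gamma\,V .
\end{equation}

\emph{The arcs are short.} If two different strands $e,f$ lie on the same arc, then one of them is the next pin after the other, in the sense of Proposition \ref{p:route}. The typical particles of a single strand all start at one site. Therefore
\begin{equation}\label{e:arcs}
\Ex\sum_iU_i^2\le2\eps\,\Ex N^2+\Ex\sum_xn_x(0)^2\le C\gamma V^2+CV .
\end{equation}

\emph{The arcs are permuted uniformly.} The arcs do not depend on the routing at $v$, which joins them according to a uniform permutation of $g$ objects. Given its cycle type, each cycle $\mathcal C$ is a uniform subset of its size. The variance formula for sampling without replacement gives
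\[
\Ex\Bigl[\sum_{\mathcal C}\Bigl(\sum_{i\in\mathcal C}U_i-U\frac{|\mathcal C|}g\Bigr)^2\Bigm|U_1,\dots,U_g\Bigr]\le\sum_iU_i^2 .
\]
Decreasing rearrangement does not increase Euclidean distances. Combine this with \eqref{e:mass}, \eqref{e:arcs} and $X/V\to\rl$. Outside an event of probability $2\gamma$, the ordered cycle lengths divided by $V$ are within mean distance $C\sqrt\gamma+o(1)$ of $\rl$ times the ordered sequence $(|\mathcal C|/g)$. Since $g\ge\gamma^{-12}$, letting $\gamma\to0$ proves the convergence in (b).

Under PD(1), the parts of size at least $y$ have mean total $(1-y)_+$. Together with $\Ex(N/V)^2\le C$ this gives \eqref{e:macro}. Comparing \eqref{e:macro} for small $\alpha$ with $\Ex X/V\to\rl$ shows that moving cycles of bounded length have vanishing density. Part (a) now follows from Corollary \ref{c:lln}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:main}]
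The convergence holds along every sequence, so it is uniform in $\ell$. Taking $\alpha=\rl/2$ in \eqref{e:macro} gives the second statement, and taking $\alpha$ small gives $\liminf\rl^-(L)\ge\rl$. Conversely, Lemma \ref{l:apriori} gives $\sum_{q>Q}c_{L,\ell}(q)\le\Ex X/V+C/Q$, so $\limsup\rl^+(L)\le\rl$.
\end{proof}

\section{Conclusion}
Theorem \ref{t:main} compares with the infinite-range results as follows.
\begin{itemize}
\item For finite $\lambda$, the expression \eqref{e:formula} is correct throughout the condensed phase and without a source term. It holds on the complete graph, and it is also the large-range limit in every dimension $d\ge3$ when the thermodynamic limit is taken first.
\item For hard cores with $r_\mu>0$, put $\omega=\sqrt{r_\mu^2+(1-\mu)^2/4}$ and $\rho_{\rm cr}=\frac12-\omega$. Then $2\omega=\tanh\beta\omega$, $\rho=\mu/2$ and
\[
\rl=\rho-\rho_{\rm cr}e^{\beta(\rho-\rho_{\rm cr})}.
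\]
This is the formula of Boland and Pul\'e, here in the grand-canonical ensemble.
\item For hard cores with $\mu=1$ and $\beta>2$ we get $\rl=\frac12\bigl(1-\sqrt{1-4r_\mu^2}\bigr)>r_\mu^2$. By Theorem \ref{t:main}(c), the long cycle density strictly exceeds the condensate density for all large finite $L$. The discrepancy found in \cite{BP} is thus not an artefact of infinite range.
\end{itemize}
Macroscopic cycles are obtained at fixed $L$, but the exact density and the Poisson--Dirichlet law are obtained only as $L\to\infty$. The condensate density is bounded only from above, and the nearest-neighbour model is not covered.

\end{document}
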